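\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rd}{\,{\rm d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\A}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Proof}{\noindent{\sl Proof.~}}
\newcommand{\Step}[2]{\par\smallskip\noindent$\bullet~$\textsc{Step #1. }\textit{#2}}
\newcommand{\qed}{\hfill$\square$\par\medskip}

\begin{document}
\title{\textbf{Harnack Inequalities for Nonlocal Nonlinear\\ Diffusion Equations with Measurable Kernels}}
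\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Harnack inequality for nonnegative local weak solutions of $\partial_tu+\A_tF(u)=0$, where $\A_t$ is a nonlocal operator of order $2s$ whose symmetric kernel is only measurable in space and time. For $F(u)=u^m$ the result covers every $m>(N-2s)_+/N$, and it is false for all the remaining exponents. No upper growth condition is imposed on $F$: a single constant serves for all the nonlinearities with $F(u)/u$ nondecreasing. For these we deduce absolute upper bounds and Harnack inequalities of elliptic type on arbitrary bounded open sets. For time-independent kernels and $F$ of power-like growth we also obtain matching boundary estimates. The main tool is a local $L^1$ estimate whose weight depends on the distribution function of the solution.
\end{abstract}

\tableofcontents

\section{Introduction}

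Among the a priori estimates for a diffusion equation, the Harnack inequality has a special place, since it controls a positive solution from above and from below without any knowledge of its initial or boundary data. Our aim is to establish it for the nonlocal filtration equation
\begin{equation}\label{eq}
\partial_tu+\A_tF(u)=0,\qquad \A_tf(x)={\rm P.V.}\int_{\RR^N}\big(f(x)-f(y)\big)K(t,x,y)\rd y .
\end{equation}
Here $N\ge1$, $0<s<1$ and $u\ge0$. The kernel is measurable, symmetric in $(x,y)$, and comparable to $|x-y|^{-N-2s}$. On the continuous nonlinearity we make a one-sided assumption:
\begin{equation}\label{F}
F(u)/u^\mu\ \mbox{ is positive and nondecreasing, for some }\ \frac{(N-2s)_+}{N}<\mu\le1 .
\end{equation}
The case $\mu=1$ contains all the porous medium powers $u^m$, $m\ge1$, and every convex $F$ that vanishes exactly at $0$. Exponents $\mu<1$ add the supercritical fast diffusion range.

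Bonforte and V\'azquez \cite{BV} proved Harnack inequalities for $F(u)=u^m$, $m>1$, and the spectral fractional Laplacian. Their estimates concern solutions of the homogeneous Dirichlet problem in a smooth domain, and hold after a waiting time. They rest on Green function bounds and on the B\'enilan--Crandall time monotonicity. Such monotonicity fails for local solutions, and there is no elliptic Green function when the kernel depends on time.

\medskip
\noindent{\sc The main results.} Let $k,r>0$ and $\theta=\frac12\delta_0\,r^{2s}k/F(k)$. Let $u$ be nonnegative in $\RR^N$ and solve \eqref{eq} in the cylinder $[0,4\theta]\times B_{4r}$ only. We prove in Theorem \ref{thm.H} that
\begin{equation}\label{Intro.H}
\sup_{[\theta,2\theta]\times B_r}u\ge Hk\qquad\Longrightarrow\qquad \inf_{[3\theta,4\theta]\times B_r}u\ge\frac kH .
\end{equation}
The constants $\delta_0$ and $H$ depend only on $N,s,\mu$ and the ellipticity of $K$. In particular, \emph{they are the same for all the nonlinearities with $\mu=1$}, however strong the degeneracy or the growth, and they are stable both as $m\to1$ and as $m\to\infty$. The range in \eqref{F} is optimal, by Proposition \ref{prop.sharp}. Corollary \ref{cor.SFL} transfers \eqref{Intro.H} to local solutions of the spectral equation of \cite{BV}.

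The two sides of \eqref{Intro.H} are linked by the time integral of
\begin{equation}\label{T}
\T(t)=\int_{\RR^N}\frac{F(u(t,y))}{(r+|y|)^{N+2s}}\rd y ,
\end{equation}
which measures the rate at which mass jumps into $B_r$. For $\mu=1$ and $\tau=2\theta$, Corollary \ref{cor.upper} and Theorem \ref{thm.lower} give
\[
\sup_{B_r}u(t)\le C\Big(k+\int_{t-\tau}^t\T\Big),\qquad
\inf_{B_r}u(t+\tau)\ge c\,\min\Big\{k,\int_{t-\tau}^t\T\Big\},
\]
for subsolutions and supersolutions respectively.

Section \ref{sect.Dir} treats the Dirichlet problem in an arbitrary bounded open set $\Omega$, with $\mu=1$. We obtain an absolute bound and, after an explicit time $t_*$, an elliptic Harnack inequality on interior subsets $\Omega_r$:
\[
\int_{\|u(t)\|_\infty}^\infty\frac{{\rm d}\sigma}{F(\sigma)}\ge \frac{c\,t}{|\Omega|^{2s/N}},\qquad\qquad \sup_\Omega u(t)\le C\inf_{\Omega_r}u(t).
\]
Again the constants do not depend on $F$. If $K$ is independent of time and $F(u)/u^m$ is nonincreasing for some $m$, Theorem \ref{thm.GHP} gives
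\[
F(u(t,x))\asymp F(\|u(t)\|_\infty)\,\Phi_1(x)\qquad\mbox{for }t\ge2t_*\mbox{ and a.e. }x\in\Omega ,
\]
where $\Phi_1$ is the first eigenfunction.

\medskip
\noindent{\sc Earlier work.} For local equations, the intrinsic Harnack inequality is due to DiBenedetto \cite{D88} and, with measurable coefficients, to DiBenedetto, Gianazza and Vespri \cite{DGV,DGVbook}. Dahlberg and Kenig \cite{DK} treated general $F$ under two-sided power bounds. The linear case $F(u)=u$ of \eqref{Intro.H} is the theorem of Kassmann and Weidner \cite{KW}.

The global theory of \cite{BV} was continued in \cite{BFR,BFV}, extended to power-like $F$ in \cite{BFM}, and complemented with boundary regularity in \cite{HJX}. For local solutions of the fractional porous medium equation, the closest results are the local boundedness of De Filippis \cite{DF}, and the integral Harnack inequality and expansion of positivity of Cassanello, De Filippis and Stanko \cite{CDS}. We know of no earlier pointwise Harnack inequality for local solutions of \eqref{eq} with $F(u)=u^m$, $m\neq1$.

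\medskip
\noindent{\sc New method.} Estimates that are uniform in $F$ should be of $L^1$ type, like those of \cite{HP,BV14}. They need a cut-off $\psi$ with $\A_t\psi$ bounded, and for measurable kernels with $s\ge1/2$ a smooth cut-off does not have this property. Testing with powers of $F(u)$, the usual remedy, brings in the upper growth of $F$.

Instead we multiply $\psi$ by a weight between $1$ and $2$ that depends on the \emph{rank} of the point $x$, that is, on the measure of the set where $u>u(x)$. The rank is the same for $u$ and $F(u)$. The dissipation it produces absorbs the cut-off error on each level set separately, so the shape of $F$ is irrelevant. We then run De Giorgi iterations with levels that move in time, a device taken from \cite{KW}. The lower bound comes from an alternative between two iterations, one driven by long jumps and one by short jumps.

\section{Preliminaries}

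We write $a\wedge b=\min\{a,b\}$, $E^c=\RR^N\setminus E$, and $f\asymp g$ if $cg\le f\le Cg$. Balls are centred at the origin unless otherwise stated. Suprema and infima of functions of $x$ are essential. For a continuous function $Y$, the inequality $Y'\le f$ means that $Y(t_2)-Y(t_1)\le\int_{t_1}^{t_2}f$ whenever $t_1<t_2$.

We always assume that $K(t,x,y)=K(t,y,x)$ is measurable, with
\[
\Lambda^{-1}|x-y|^{-N-2s}\le K(t,x,y)\le\Lambda|x-y|^{-N-2s},
\]
and that $F\in C([0,\infty))$ satisfies \eqref{F}. Thus $F$ is an increasing homeomorphism of $[0,\infty)$, and we put $\beta=F^{-1}$. A constant is \emph{universal} if it depends only on $N,s,\Lambda,\mu$. The letters $c,C$ denote positive universal constants, unless otherwise stated. We fix the exponents
\[
\nu=\frac{2s}N,\qquad \vartheta=\mu+\nu-1\in(0,\nu],\qquad \eps=\frac{1\wedge\vartheta}4,\qquad b=\frac2\eps,\qquad \alpha=\frac{1+s}2 .
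\]
We recall that a nonnegative sequence with $x_{j+1}\le A\lambda^jx_j^{1+\nu}$, $\lambda>1$, tends to zero if $x_0^\nu\le A^{-1}\lambda^{-1/\nu}$.

The \emph{cut-offs of a pair of radii} $1\le\rho<R\le4$ are
\[
\eta(x)=1\wedge\Big(1-\frac{2(|x|-\rho)}d\Big)_+,\qquad \psi=\eta^p,\qquad\mbox{where }d=R-\rho,\quad p=\frac4{1-s}.
\]

\begin{lem}\label{lem.cut}
For every measurable set $E$ and every $x\in\supp\eta$,
\begin{equation}\label{FK}
\int_{E^c}K(t,x,y)\rd y\ge c\,|E\cap B_R|^{-\nu}-Cd^{-2s}.
\end{equation}
For every $x\in\RR^N$ and $0<\omega\le1$,
\begin{equation}\label{cut}
\int_{\RR^N}\big(|\psi(x)-\psi(y)|-\omega\psi(x)\big)_+K(t,x,y)\rd y\le Cd^{-2s}\big(1+\omega^{-\alpha}\psi(x)\big).
\end{equation}
\end{lem}

\Proof Among sets of a given measure, the integral of $|x-y|^{-N-2s}$ over the complement is smallest for the ball centred at $x$. We apply this to $E\cap B_R$ and subtract the integral over $B_R^c$, which is at most $Cd^{-2s}$. This proves \eqref{FK}.

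For \eqref{cut}, let $z=2|x-y|/d$, so that $|\eta(x)-\eta(y)|\le z$. Where $z\ge\eta(x)$ we have $|\psi(x)-\psi(y)|\le1\wedge(2z)^p$, and the contribution is at most $Cd^{-2s}$. Where $z<\eta(x)$ we have $|\psi(x)-\psi(y)|\le C\psi(x)z/\eta(x)$. Since $(a-\omega)_+\le a^{1+s}\omega^{-s}$ and $1+s>2s$, this region contributes at most $Cd^{-2s}\psi\eta^{-2s}\omega^{-s}$. If $\eta^{-2s}\le\omega^{-(1-s)/2}$, then $\psi\eta^{-2s}\omega^{-s}\le\psi\omega^{-\alpha}$. Otherwise $\omega^{-1}<\eta^{-4s/(1-s)}$, and $\psi\eta^{-2s}\omega^{-s}\le\eta^{p-2s(1+s)/(1-s)}\le1$.\qed

\section{Precise statement of the problem}

We always write $v=F(u)$, and
\[
\E_t(f,g)=\frac12\iint_{\RR^N\times\RR^N}\big(f(x)-f(y)\big)\big(g(x)-g(y)\big)K(t,x,y)\rd x\rd y .
\]

\begin{defn}\label{def.sol}
Let $I$ be a compact interval and $B$ an open ball. A measurable function $u:I\times\RR^N\to[0,\infty)$ is a {\sl subsolution} of \eqref{eq} in $I\times B$ if:
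\begin{itemize}
\item $u\in C(I;L^1_{\rm loc}(B))$, $v\in L^2(I;H^s_{\rm loc}(B))$, and $\T\in L^1(I)$;
\item for all $t_1<t_2$ in $I$ and all bounded $0\le\xi\in H^s(\RR^N)$ with compact support in $B$,
\begin{equation}\label{weak}
\int u(t_2)\xi\rd x-\int u(t_1)\xi\rd x+\int_{t_1}^{t_2}\E_t(v(t),\xi)\rd t\le0 .
\end{equation}
\end{itemize}
For a {\sl supersolution} the inequality is reversed, and for a {\sl solution} it is an equality.
\end{defn}

\noindent\textbf{Remarks.} (i) These are the usual local energy solutions. We do not assume that they are bounded, and the tail need only be integrable in time.

\noindent(ii) The class of equations is invariant under translations and under the scaling
\begin{equation}\label{scal}
\tilde u(t,x)=\frac1k\,u\Big(\frac{r^{2s}k}{F(k)}\,t,\ rx\Big),\qquad \tilde F(\sigma)=\frac{F(k\sigma)}{F(k)} .
\end{equation}
This preserves $\Lambda$ and $\mu$, and divides $\int\T\rd t$ by $k$. We can therefore \emph{normalize} to $r=k=F(1)=1$. In that case \eqref{F} gives
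\begin{equation}\label{Fnorm}
F(\sigma)\le\sigma^\mu\ \mbox{ on }[0,1],\qquad F(\sigma)\ge\sigma^\mu\ \mbox{ and }\ {\rm d}F(\sigma)\ge\mu\sigma^{\mu-1}{\rm d}\sigma\ \mbox{ on }[1,\infty).
\end{equation}
In statements about the ball $B_4$, the function $\T$ is \eqref{T} with $r=1$.

\section{First set of estimates}

Let $\psi\ge0$ be any Lipschitz function with compact support in $B$, and let $g:[0,\infty)\to[0,\infty)$ be bounded and monotone. By symmetry,
\begin{equation}\label{Eg}
\E_t(v,g(u)\psi)=\iint_{\{u(x)>u(y)\}}\big(v(x)-v(y)\big)\big[g(u(x))\psi(x)-g(u(y))\psi(y)\big]K\rd x\rd y .
\end{equation}
The square bracket equals
\begin{equation}\label{split}
\big(g(u(x))-g(u(y))\big)\psi(x)+g(u(y))\big(\psi(x)-\psi(y)\big).
\end{equation}
The first term has a sign. The second contributes at most $\|g\|_\infty|v(x)-v(y)||\psi(x)-\psi(y)|K$ to the integrand. This function is integrable in $(t,x,y)$, by the Cauchy--Schwarz inequality near $\supp\psi$ and the condition on $\T$ elsewhere. Hence \eqref{Eg} makes sense for all such $g$, and Fatou's lemma applies along bounded, pointwise convergent sequences of them.

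\begin{lem}[Entropy inequalities]\label{lem.ent}
Let $G(\sigma)=\int_0^\sigma g$. If $u$ is a subsolution and $g$ is nondecreasing, then
\[
\frac{\rm d}{{\rm d}t}\int G(u)\psi\rd x\le-\E_t(v,g(u)\psi).
\]
If $u$ is a supersolution and $g$ is nonincreasing, the reverse inequality holds.
\end{lem}

\Proof We use the convexity argument of Alt and Luckhaus \cite{AL}. Suppose first that $g\circ\beta$ is Lipschitz. Then $\xi(t)=g(u(t))\psi$ is admissible in \eqref{weak} for a.e. $t$. Since $G$ is convex,
\[
\int\big[G(u(t))-G(u(t-h))\big]\psi\le\int\big(u(t)-u(t-h)\big)\xi(t)\le-\int_{t-h}^t\E_{t'}(v(t'),\xi(t))\rd t' .
\]
We divide by $h$, integrate over $t\in(t_1+h,t_2)$ and let $h\to0$. The Steklov averages of $\xi$ are uniformly bounded and converge in $L^2_tH^s_x$, so the claim follows.

A general $g\circ\beta$ is the pointwise limit of its piecewise affine interpolants on finite sets that exhaust the rationals and its discontinuities. We conclude by Fatou's lemma. For supersolutions $G$ is concave and all the inequalities are reversed.\qed

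\begin{lem}[Moving levels]\label{lem.mov}
Let $Y(t,k)$ be continuous, and locally Lipschitz in $k$ uniformly in $t$. Suppose that $\partial_tY\le f$ for every $k$ in an open interval, where $f(t,k)$ is measurable and, locally in $k$, bounded above by an integrable function of $t$. If $k(t)$ is absolutely continuous, then
\[
\frac{\rm d}{{\rm d}t}Y(t,k(t)+z)\le\big(f+k'(t)\,\partial_kY\big)(t,k(t)+z)
\]
for a.e. $z$ such that the shifted curve stays in that interval.
\end{lem}

\Proof The hypotheses imply that $f$ is locally integrable. For $0\le\zeta\in C_c^1(\RR)$, multiply $\partial_tY(t,\sigma)\le f(t,\sigma)$ by $\zeta(\sigma-k(t))$, integrate in $(t,\sigma)$, and integrate by parts in $t$ and then in $\sigma$. The result is the claim averaged against $\zeta(z)\rd z$. Hence the claim holds for a.e. $z$ between rational times, and by continuity between all times.\qed

\section{Weighted $L^1$-estimates}

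This section contains the key estimate. Fix radii $1\le\rho<R\le4$ with their cut-off $\psi$, and let $V=|B_4|$. For $\sigma\in\RR$ set
\[
\Theta(t,\sigma)=\int_{\{u(t)>\sigma\}}\psi\rd x,\qquad e(t,\sigma)=|\{u(t)>\sigma\}\cap B_R| ,
\]
so that $\Theta\le e\le V$. On $[0,V]$ consider the concave function $\varphi_-$ and the convex function $\varphi_+$ given by
\[
\varphi_\pm(0)=0,\qquad \varphi_-'(z)=2-(z/V)^\eps,\qquad \varphi_+'(z)=1+(z/V)^\eps .
\]
We define
\[
\cP(t,k)=\int_k^\infty\varphi_-(\Theta(t,\sigma))\rd\sigma,\qquad \cQ(t,h)=\int_0^h\varphi_+(\Theta(t,\sigma))\rd\sigma .
\]
Since $z\le\varphi_\pm(z)\le2z$, these are equivalent to truncated masses:
\begin{equation}\label{equiv}
\int(u-k)_+\psi\le\cP\le2\int(u-k)_+\psi,\qquad \int(u\wedge h)\psi\le\cQ\le2\int(u\wedge h)\psi .
\end{equation}

\begin{prop}[Weighted $L^1$-estimates]\label{prop.L1}
Let $k\ge0$, $h>0$ and $w=(v-F(k))_+$. If $u$ is a subsolution in $I\times B_4$, then
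\begin{equation}\label{sub}
\begin{split}
\partial_t\cP(t,k)&+\frac{c}{e(t,k)^{\nu}}\int w\psi\rd x+c\int_k^\infty\frac{\Theta^{1+\eps}}{e^{\nu}}\rd F(\sigma)\\
&\le Cd^{-b}\int_{B_R}w\rd x+2\Lambda\,\Theta(t,k)\sup_{y\in\supp\psi}\int_{B_R^c}\frac{w(x)\rd x}{|x-y|^{N+2s}} .
\end{split}
\end{equation}
If $u$ is a supersolution in $I\times B_4$, then
\begin{equation}\label{sup}
\partial_t\cQ(t,h)\ge c\int_0^h\frac{\Theta^{1+\eps}}{e^{\nu}}\rd F(\sigma)-Cd^{-b}\int_{B_R}v\rd x .
\end{equation}
The quotients are understood to be $0$ when $e=0$.
\end{prop}

\Proof We introduce the rank function
\[
\gamma(t,\sigma)=V^{-\eps}\int_0^1\big[z\,\Theta(t,\sigma-)+(1-z)\,\Theta(t,\sigma)\big]^\eps\rd z\in[0,1],
\]
which is nonincreasing in $\sigma$, and the weights
\[
g_-(t,\sigma)=(2-\gamma(t,\sigma))\chi_{\{\sigma>k\}},\qquad g_+(t,\sigma)=(1+\gamma(t,\sigma))\chi_{\{\sigma<h\}} .
\]

\Step{1}{The chain rule.} We claim that, for subsolutions and supersolutions respectively,
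\begin{equation}\label{chain}
\partial_t\cP\le-\E_t(v,g_-(t,u)\psi),\qquad \partial_t\cQ\ge-\E_t(v,g_+(t,u)\psi).
\end{equation}
For $\kappa>0$ let $\Theta_\kappa(t,\sigma)=\kappa^{-1}\int_\sigma^{\sigma+\kappa}\Theta(t,\cdot)$. This is continuous in $t$, uniformly in $\sigma$, because $u\in C(I;L^1_{\rm loc})$. With $J=(k,\infty)$, put
\[
\cP_\kappa(t)=\int_J\varphi_-(\Theta_\kappa(t,\sigma))\rd\sigma,\qquad
g_\kappa(t,\sigma)=\frac1\kappa\int_{(\sigma-\kappa,\sigma)\cap J}\varphi_-'(\Theta_\kappa(t,\sigma'))\rd\sigma' .
\]
The function $g_\kappa$ takes values in $[0,2]$, is nondecreasing in $\sigma$ and is continuous in $t$. For $t_i<t_{i+1}$, concavity, Fubini's theorem and Lemma \ref{lem.ent} give
\[
\begin{split}
\cP_\kappa(t_{i+1})-\cP_\kappa(t_i)&\le\int_0^\infty g_\kappa(t_i,\sigma)\big[\Theta(t_{i+1},\sigma)-\Theta(t_i,\sigma)\big]\rd\sigma\\
&\le-\int_{t_i}^{t_{i+1}}\E_t\big(v,g_\kappa(t_i,u)\psi\big)\rd t .
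\end{split}
\]
We sum over a partition, let its mesh go to zero, and then let $\kappa\to0$, using Fatou's lemma each time. For $0<z<1$ we have $\Theta_\kappa(t,\sigma-z\kappa)\to z\Theta(t,\sigma-)+(1-z)\Theta(t,\sigma)$. Hence $g_\kappa\to g_-$ at every point, and the first claim follows.

For the second we use $\varphi_+$ and $J=(-\kappa,h-\kappa)$, noting that $\Theta$ does not depend on $t$ when $\sigma<0$. Now $g_\kappa$ is nonincreasing on $[0,\infty)$ and tends to $g_+$, and the inequalities are reversed.

\Step{2}{An estimate on a single level set.} Fix $t$ and $\sigma\ge0$, and let $E=\{u>\sigma\}$, $\Theta=\Theta(t,\sigma)$, $e=e(t,\sigma)$. For $x\in E$ put $\omega(x)=(\Theta/V)^\eps-\gamma(u(x))$. Then
\begin{equation}\label{gap}
0\le\omega(x)\le\gamma(u(y))-\gamma(u(x))\qquad\mbox{for all }x\in E,\ y\in E^c .
\end{equation}
The map $(x,z)\mapsto z\Theta(t,u(x)-)+(1-z)\Theta(t,u(x))$ sends the measure $\psi\rd x\rd z$ on $E\times(0,1)$ to Lebesgue measure on $(0,\Theta)$. This is the usual transformation by the distribution function, with $z$ breaking the ties. Using Jensen's inequality in the second formula, we find
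\begin{equation}\label{moments}
\int_E\omega\psi=c\,\Theta^{1+\eps},\qquad
\int_E\omega^{-\alpha}\psi\le C\int_0^\Theta(\Theta^\eps-z^\eps)^{-\alpha}\rd z\le C\Theta^{1-\eps},
\end{equation}
because $\alpha<1$. Consider
\[
\mathcal J(\sigma)=\int_{E\cap B_R}\int_{E^c}\big[\omega(x)\psi(x)-2|\psi(x)-\psi(y)|\big]K\rd y\rd x .
\]
The bracket is at least $\frac12\omega\psi(x)-2\big(|\psi(x)-\psi(y)|-\frac14\omega\psi(x)\big)_+$. So \eqref{FK}, \eqref{cut} and \eqref{moments} yield
\[
\mathcal J(\sigma)\ge c\,\Theta^{1+\eps}e^{-\nu}-Cd^{-2s}\big(e+\Theta^{1-\eps}\big).
\]
We write
\[
\Theta^{1-\eps}=\big(\Theta^{1+\eps}e^{-\nu}\big)^{\frac{1-\eps}{1+\eps}}\big(e^{\nu(1-\eps)/(2\eps)}\big)^{\frac{2\eps}{1+\eps}}
\]
and apply Young's inequality. Since $\nu(1-\eps)\ge2\eps$ and $e\le V$, we obtain
\begin{equation}\label{J}
\mathcal J(\sigma)\ge c\,\Theta^{1+\eps}e^{-\nu}-Cd^{-b}e .
\end{equation}

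\Step{3}{Integration over the levels.} We insert $v(x)-v(y)=\int\chi_{\{u(y)\le\sigma<u(x)\}}\rd F(\sigma)$ in \eqref{Eg}. This gives $\E_t(v,g_\pm(u)\psi)=\int_0^\infty S_\pm(\sigma)\rd F(\sigma)$, where
\[
S_\pm(\sigma)=\int_E\int_{E^c}\big[g_\pm(u(x))\psi(x)-g_\pm(u(y))\psi(y)\big]K\rd y\rd x .
\]

If $\sigma<k$, then $g_-(u(y))=0$ and $S_-(\sigma)\ge0$. Let $\sigma\ge k$. By \eqref{split} and \eqref{gap}, the bracket in $S_-$ is at least
\[
\omega(x)\psi(x)-2|\psi(x)-\psi(y)|+\psi(x)\chi_{\{u(y)\le k\}} .
\]
We use this for $x\in B_R$. For $x\notin B_R$ the bracket is at least $-2\psi(y)\chi_{\{u(y)>k\}}$. With \eqref{FK} we get
\[
S_-(\sigma)\ge\mathcal J(\sigma)+\big(c\,e(t,k)^{-\nu}-Cd^{-2s}\big)\Theta-2\int_{\{u>k\}}\psi(y)\int_{E\setminus B_R}K\rd x\rd y .
\]
Since $\int_k^\infty\chi_{\{u>\sigma\}}\rd F(\sigma)=w$, inequality \eqref{sub} follows from \eqref{chain} and \eqref{J}.

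If $\sigma\ge h$, then $g_+(u(x))=0$ and $S_+(\sigma)\le0$. If $\sigma<h$, the bracket in $S_+$ is nonpositive for $x\notin B_R$, and is at most $-\omega(x)\psi(x)+2|\psi(x)-\psi(y)|$ for $x\in B_R$. Hence $-S_+(\sigma)\ge\mathcal J(\sigma)$, which gives \eqref{sup}.\qed

\noindent\textbf{Remarks.} (i) The proof uses only the continuity and monotonicity of $F$. Taking $k=0$ and $h\to\infty$, we see that every solution satisfies
\begin{equation}\label{HP}
\int u(t)\psi\rd x\le2\int u(t')\psi\rd x+Cd^{-b}\Big|\int_t^{t'}\T\Big|\qquad\mbox{for all }t,t'\in I .
\end{equation}
For $t<t'$ this holds for supersolutions. It replaces the estimates of \cite{HP,BV14} when the kernel is measurable.

\noindent(ii) Working level by level with the distribution function is in the spirit of Talenti's method \cite{Ta}.

\section{Quantitative upper bounds}

\begin{thm}[Local upper bound]\label{thm.upper}
There are universal constants $C,q\ge1$ with the following property. Let $F(1)=1$, $1\le\rho<R\le3$ and $0<\tau<t_2-t_1\le1$. If $u$ is a subsolution in $[t_1,t_2]\times B_4$, then
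\[
\sup_{[t_1+\tau,t_2]\times B_\rho}u\le CS^q,\qquad S=\frac1{(R-\rho)\tau}\Big(2+\int_{t_1}^{t_2}\T\rd t+\int_{t_1}^{t_2}\!\!\int_{B_R}u\rd x\rd t\Big).
\]
\end{thm}

\Proof Let $d=R-\rho$, $R_j=\rho+2^{-j}d$, $B^j=B_{R_j}$ and $t^j=t_1+(1-2^{-j})\tau$. We denote by $\psi_j,\Theta_j,e_j$ the objects attached to the pair $R_{j+1}<R_j$. The symbol $\Gamma_j$ stands for any factor $C(2^jS)^{b'}$ with universal $C,b'$.

\Step{1}{The levels.} Let $M\ge1$. We define recursively, for $t\in[t^j,t_2]$,
\[
k_0(t)=M+C_1d^{-N-2s}\int_{t_1}^t\T,\qquad w_j=\big(v-F(k_j(t))\big)_+,
\]
\[
k_{j+1}(t)=k_j(t)+2^{-j}M+C_1\Big(\frac{2^j}d\Big)^{N+2s}\int_{t^j}^t\int_{B^j}w_j .
\]
Let $y\in\supp\psi_j$. If $x\notin B_R$, then $|x-y|\ge cd(1+|x|)$. If $x\in B^i\setminus B^{i+1}$ with $i<j$, then $|x-y|\ge2^{-i-3}d$ and $w_j\le w_i$. Hence, for a universal $C_1$,
\[
2\Lambda\int_{(B^j)^c}\frac{w_j(x)\rd x}{|x-y|^{N+2s}}\le C_1d^{-N-2s}\Big(\T+\sum_{i<j}2^{(N+2s)i}\int_{B^i}w_i\Big)=k_j'(t).
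\]
Since $\partial_k\cP\le-\Theta$, the motion of the level cancels the last term of \eqref{sub}. Precisely, we apply Lemma \ref{lem.mov} to $k_j(t)+z$, let $z\downarrow0$, and average over the initial time in $[t^j,t^{j+1}]$. By \eqref{equiv} we obtain
\begin{equation}\label{en}
\sup_{t\ge t^{j+1}}\int_{B^{j+1}}(u-k_j)_++\int_{t^{j+1}}^{t_2}\Big[\frac{\int w_j\psi_j}{e_j(t,k_j)^{\nu}}+\int_{k_j}^\infty\frac{\Theta_j^{1+\eps}}{e_j^\nu}\rd F\Big]\rd t\le\Gamma_jZ_j ,
\end{equation}
where
\[
Z_j=\int_{t^j}^{t_2}\int_{B^j}\big[w_j+(u-k_j)_+\big]\rd x\rd t .
\]
The sequence $Z_j$ is nonincreasing, and $Z_0\le C_2S$.

\Step{2}{The recursion.} Suppose that $k_j\le4M$. For $t\ge t^{j+1}$ and $\sigma\ge k_{j+1}(t)$ we have $\sigma-k_j\ge2^{-j}\sigma/5$. The first term of \eqref{en} then gives $e_{j+1}(t,\sigma)\le\Gamma_jZ_j/\sigma$. We insert this in \eqref{en} at step $j+1$ and use \eqref{Fnorm}:
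\[
\int_{t^{j+2}}^{t_2}\int w_{j+1}\psi_{j+1}\le\Gamma_jM^{-\nu}Z_j^{1+\nu},\qquad
\int_{t^{j+2}}^{t_2}\int_{k_{j+1}}^\infty\Theta_{j+1}^{1+\eps}\,\sigma^\vartheta\rd\sigma\rd t\le\Gamma_jZ_j^{1+\nu}.
\]
By H\"older's inequality,
\[
\int_{t^{j+2}}^{t_2}\int(u-k_{j+1})_+\psi_{j+1}=\int_{t^{j+2}}^{t_2}\int_{k_{j+1}}^\infty\Theta_{j+1}
\le\big(\Gamma_jZ_j^{1+\nu}\big)^{\frac1{1+\eps}}\Big(\int_M^\infty\sigma^{-\vartheta/\eps}\rd\sigma\Big)^{\frac\eps{1+\eps}} .
\]
Since $\nu\ge\vartheta\ge4\eps$ and $Z_j\le C_2S$, we conclude that
\begin{equation}\label{rec}
Z_{j+2}\le C(2^jS)^{b'}M^{-\eps}Z_j^{1+\eps}.
\end{equation}

\Step{3}{Conclusion.} Let $\lambda=\max\{2^{b'/\eps},2^{N+3}\}$ and $M=C_3S^q$, with $C_3,q$ large. We claim that $Z_i\le C_2S\lambda^{1-i}$ for all $i$. This is true for $i=0,1$. If it holds for $i\le j+1$, then $k_j\le3M+CS^{N+3}\le4M$, and \eqref{rec} gives the claim for $i=j+2$. Thus $Z_j\to0$ with $k_j\le4M$, so $u\le4M$ in the smaller cylinder. By continuity in $L^1$, the bound holds at each time.\qed

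\begin{cor}\label{cor.upper}
Let $\mu=1$, $0<\delta\le1$ and $k>0$. If $u$ is a subsolution in $[t-\tau,t]\times B_{4r}$ and $\tau F(k)\ge\delta r^{2s}k$, then
\[
\sup_{B_r}u(t)\le C(N,s,\Lambda,\delta)\Big(k+\int_{t-\tau}^t\T\Big).
\]
\end{cor}

\Proof The hypothesis persists if $k$ is replaced by $k+\int\T$. After normalizing at this level we have $\tau\ge\delta$, $\int\T\le1$ and $u\le1+v$. We apply Theorem \ref{thm.upper} on $[t-\delta,t]$.\qed

\section{Quantitative positivity estimates}

\begin{thm}[Local lower bound]\label{thm.lower}
There are universal constants $\delta_0\in(0,1/4]$ and $C_0$ with the following property. Let $u$ be a supersolution in $[t_0-2\tau,t_0]\times B_{4r}$, and let $k>0$ satisfy
\[
\tau F(k)\le\delta_0\,r^{2s}k\qquad\mbox{and}\qquad\int_{t_0-2\tau}^{t_0-\tau}\T\rd t\ge C_0k .
\]
Then $u(t_0)\ge k/2$ a.e. in $B_r$.
\end{thm}

\Proof We normalize and take $t_0=0$, so that $\tau\le\delta_0$.

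\Step{1}{An energy inequality.} Fix a pair of radii with cut-off $\eta$, a level $\kappa>0$ and a number $\ell\ge F(\kappa)$. Let
\[
g(\sigma)=(\ell-F(\sigma))\chi_{\{\sigma<\kappa\}},\qquad A=\{u(t)<\kappa\},\qquad Y(t,\kappa)=\int\eta^2\int_{u(t,x)}^\infty g(\sigma)\rd\sigma\rd x .
\]
Lemma \ref{lem.ent} gives $\partial_tY\le\E_t(v,g(u)\eta^2)$. In \eqref{Eg} only the points $y\in A$ contribute. Suppose that also $x\in A$, and write $g_x=g(u(x))$, $\eta_x=\eta(x)$. The factor multiplying $K$ is then
\[
(g_y-g_x)(g_x\eta_x^2-g_y\eta_y^2)=g_xg_y(\eta_x-\eta_y)^2-(g_x\eta_x-g_y\eta_y)^2 .
\]
It is at most $\ell^2(\eta_x-\eta_y)^2$, and it is nonpositive if $x\notin B_R$. Therefore
\begin{equation}\label{Y}
\partial_tY\le C\ell^2d^{-2s}|A\cap B_R|-\int_Ag_y\eta_y^2\int_{A^c}\big(v(x)-v(y)\big)K\rd x\rd y .
\end{equation}
The last term is the ``good term'' of Caffarelli, Chan and Vasseur \cite{CCV}. We use it in two ways.

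\Step{2}{The iteration driven by long jumps.} For $y\in B_4$ we have $K\ge2c_1(1+|x|)^{-N-2s}$. Let $C_0=1/c_1$, and set
\[
k_j=\frac12+2^{-j-1},\qquad \kappa_j(t)=k_j-1+\Big(1\wedge c_1\int_{-2\tau}^t\T\Big),\qquad R_j=1+2^{-j},
\]
\[
a_j=\sup_{-2\tau\le t\le0}\big|\{u(t)<\kappa_j(t)\}\cap B_{R_j}\big| .
\]
Then $\kappa_j(-2\tau)\le0$, $\kappa_j=k_j$ on $[-\tau,0]$, and $a_j$ is nonincreasing.

We use \eqref{Y} with the radii $R_{j+1}<R_j$, with $\ell=2F(k_j)$, and with levels $\kappa\le k_j$, setting $Y=0$ for $\kappa\le0$. On $A$ we have $\ell/2\le g\le\ell$. The inner integral in \eqref{Y} is at least $\int(v-\ell)_+K\rd x\ge2c_1\T-C\ell$. Hence
\[
\partial_tY\le C4^j\ell^2|A\cap B_{R_j}|-c_1\ell\,\T\int_A\eta^2,\qquad 0\le\partial_\kappa Y\le\ell\int_A\eta^2 .
\]
Since $0\le\kappa_j'\le c_1\T$, Lemma \ref{lem.mov} with $z\uparrow0$ gives $Y(t,\kappa_j(t))\le C4^j\ell^2\tau a_j$. On the other hand, $Y\ge\frac\ell2\int(\kappa_j-u)_+\eta^2$ and $\kappa_j-\kappa_{j+1}=2^{-j-2}$. So
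\begin{equation}\label{it1}
a_{j+1}\le C\,8^j\,\tau F(k_j)\,a_j .
\end{equation}

\Step{3}{The iteration driven by short jumps.} We claim that, for a universal $c_2>0$ and any $j\ge0$,
\begin{equation}\label{it2}
a_j^\nu\le c_2\,16^{-j}\,\tau F(k_{j+1})\qquad\Longrightarrow\qquad u(0)\ge1/2\ \mbox{ in }B_1 .
\end{equation}
Put $d_i=2^{-j-2-i}$, $\sigma_i=k_{j+1}+d_i$, $\rho_i=R_{j+1}+d_i$, and
\[
x_i=\sup_{-2^{-i}\tau\le t\le0}\big|\{u(t)<\sigma_i\}\cap B_{\rho_i}\big| ,\qquad\mbox{so that }x_0\le a_j .
\]
We use \eqref{Y} with the radii $\rho_{i+1}<\rho_i$, the fixed level $\kappa=\sigma_i\le1$, and $\ell=F(\sigma_i)$. For $\sigma<\sigma_i$, assumption \eqref{F} gives $g(\sigma)\ge\ell(1-(\sigma/\sigma_i)^\mu)\ge\mu\ell(\sigma_i-\sigma)$. Hence, for $t\ge-2^{-i}\tau$,
\[
\frac{\mu\ell}2\int(\sigma_i-u)_+^2\eta^2\le Y\le\frac1{\mu\ell}\int g(u)^2\eta^2,\qquad Y\le\ell x_i .
\]
In \eqref{Y} we now have $v(x)-v(y)\ge g_y$. By \eqref{FK}, the function $X=Y/\ell$ satisfies
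\[
X'\le\ell\big(-c\,x_i^{-\nu}X+Cd_i^{-2}x_i\big).
\]
The size of $\ell$ affects only the speed in this inequality, and $\ell\ge F(k_{j+1})$. For $t\ge-2^{-i-1}\tau$ we get
\[
X(t)\le x_i\exp\big(-c\,2^{-i}\tau F(k_{j+1})x_i^{-\nu}\big)+Cd_i^{-2}x_i^{1+\nu}\le\frac{Cd_i^{-2}}{\tau F(k_{j+1})}\,x_i^{1+\nu}.
\]
Consequently $x_{i+1}\le C16^{i+j}(\tau F(k_{j+1}))^{-1}x_i^{1+\nu}$. Under the hypothesis of \eqref{it2} we obtain $x_i\to0$, which proves the claim.

\Step{4}{The alternative.} If the hypothesis of \eqref{it2} holds for some $j$, we are done. Otherwise $\tau F(k_{j+1})\le C16^ja_j^\nu$ for every $j$, and \eqref{it1} becomes superlinear:
\[
a_{j+2}\le C\,128^j\,a_j^{1+\nu}.
\]
Moreover $a_1\le C\delta_0$, by \eqref{it1}. If $\delta_0$ is small, then $a_j\to0$, and again $u(0)\ge1/2$ in $B_1$.\qed

In the degenerate case the integral of $\T$ can be bounded from below by the initial mass.

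\begin{cor}[Lower bounds for all times]\label{cor.mass}
Let $\mu=1$, let $u$ be a supersolution in $[0,2\tau]\times B_{4r}$, and let $M$ be the mean value of $u(0)$ on $B_r$. Then
\begin{equation}\label{mass}
\int_0^\tau\T\rd t\ge c\,\min\big\{M,\ \tau r^{-2s}F(2^{-N-3}M)\big\}.
\end{equation}
Hence, for every $k>0$ with $\tau F(k)\le\delta_0r^{2s}k$,
\[
\inf_{B_r}u(2\tau)\ge c\,\min\big\{M,\ \tau r^{-2s}F(2^{-N-3}M),\ k\big\}.
\]
\end{cor}

\Proof Let $r=1$ and $\kappa=2^{-N-3}M>0$. If $\int_0^\tau\T\le cM$ with $c$ small, then \eqref{HP} gives $\int_{B_2}u(t)\ge\frac14|B_1|M=2\kappa|B_2|$ for $t\le\tau$. Since $v\ge(u-\kappa)F(\kappa)/\kappa$, we get $\T(t)\ge cF(\kappa)$, and \eqref{mass} follows. The last claim is Theorem \ref{thm.lower}, whose first hypothesis persists when $k$ decreases.\qed

\noindent\textbf{Remark.} This is a nonlocal form of the Aronson--Caffarelli estimate \cite{AC}. It shows that the speed of propagation is infinite however flat $F$ is at the origin.

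\section{Harnack inequalities}

\begin{thm}[Intrinsic Harnack inequality]\label{thm.H}
There is a universal constant $H>1$ with the following property. Let $k,r>0$ and
\[
\theta=\frac{\delta_0}2\,\frac{r^{2s}k}{F(k)} .
\]
If $u$ is a solution in $[0,4\theta]\times B_{4r}$, then
\begin{equation}\label{H}
\sup_{[\theta,2\theta]\times B_r}u\ge Hk\qquad\Longrightarrow\qquad\inf_{[3\theta,4\theta]\times B_r}u\ge\frac kH .
\end{equation}
\end{thm}

\Proof We normalize, so that $\theta=\delta_0/2$. Suppose that $\inf_{B_1}u(t_0)<1/H$ for some $t_0\in[3\theta,4\theta]$. It suffices to show that, if $H$ is large, $u$ is bounded on $[\theta,2\theta]\times B_1$ by a universal constant independent of $H$. Put
\[
\tau_i=2^{-i-1}t_0\le2^{-i}\delta_0,\qquad I_i=[t_0-2\tau_i,t_0-\tau_i],\qquad i\ge0 .
\]
If $\mu=1$, Theorem \ref{thm.lower} with $k=1$ gives $\int_{I_0\cup I_1}\T\le2C_0$. Since $I_0\cup I_1\supset[0,2\theta]$, Corollary \ref{cor.upper} concludes the proof. From now on $\mu<1$.

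\Step{1}{Bounds for $\T$.} Let $\kappa_i=2^{-i/(1-\mu)}$. By \eqref{Fnorm}, $\tau_iF(\kappa_i)\le\delta_0\kappa_i$. Let $n\ge3$ be an integer to be chosen, and require $H\ge2/\kappa_n$. Theorem \ref{thm.lower} gives $\int_{I_i}\T\le C_0\kappa_i$ for all $i\le n$. Hence there is $\bar t\in I_n$ with
\begin{equation}\label{Tsmall}
\bar t\ge\tfrac52\theta,\qquad\int_0^{\bar t}\T\le2C_0,\qquad\T(\bar t)\le C\kappa_n^\mu .
\end{equation}

\Step{2}{The truncated mass grows slowly with the truncation.} For $L\ge2$ and $h_0\ge2$ set
\[
h_j=L^jh_0,\quad R_j=2+2^{-j},\quad s_j=(2+2^{-j-1})\theta,\quad m_j=\sup_{0\le t\le s_j}\int_{B_{R_j}}u(t)\wedge h_j\rd x .
\]
We claim that there is a universal $A\ge2^b$ such that
\begin{equation}\label{mj}
m_j\le A^{j+1}\qquad\mbox{for all }j\ge0,
\end{equation}
provided $L^\eps\ge2A^{1+\nu}$, $h_0$ is large depending on $L$, and $n$ is large depending on $h_0$. It is essential that $A$ does not depend on $L$.

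Since $u\wedge h_0\le1+h_0v$, we have $\cQ(\bar t,h_0)\le2V+Ch_0\kappa_n^\mu\le3V$ for the pair of radii $3<4$, if $n$ is large. Then \eqref{sup} and \eqref{Tsmall} give $m_0\le C\le A$.

Assume \eqref{mj} for some $j$. Let $\cQ(t)=\cQ(t,h_{j+1})$ correspond to the radii $R_{j+1}<R_j$. For $t\le s_j$ we have $\cQ(t)\le2LA^{j+1}$. For such $t$ and $h_j/2\le\sigma\le h_j$ we have $e(t,\sigma)\le2A^{j+1}/h_j$ and $\Theta(t,\sigma)\ge\Theta(t,h_j)$. Also $F(h_j)-F(h_j/2)\ge ch_j^\mu$. Integrating \eqref{sup} over $[s_{j+1},s_j]$, we find a time $t'$ in this interval with
\[
\Theta(t',h_j)^{1+\eps}\Big(\frac{h_j}{A^{j+1}}\Big)^\nu h_j^\mu\le C2^j\big(LA^{j+1}+2^{jb}\big)\le C2^jLA^{j+1}.
\]
Since $\mu+\nu=1+\vartheta\ge1+2\eps$, it follows that
\[
\big(Lh_j\Theta(t',h_j)\big)^{1+\eps}\le CL^3A^{1+\nu}h_0^{-\eps}\big(2A^{1+\nu}L^{-\eps}\big)^j\le1
\]
when $h_0$ is large. Therefore $\cQ(t')\le2m_j+2Lh_j\Theta(t',h_j)\le2A^{j+1}+2$. We apply \eqref{sup} once more, between any $t\le s_{j+1}$ and $t'$:
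\[
m_{j+1}\le2A^{j+1}+2+C2^{jb}\le A^{j+2},
\]
if $A\ge4+C$. This proves \eqref{mj}.

\Step{3}{Absorption.} We choose $L$ so that also $L\ge A^{2q}$, with $q$ from Theorem \ref{thm.upper}. Then we fix $h_0$ and $n$. By \eqref{mj},
\[
\int_{B_2}u(t)\wedge h\rd x\le A^2h^{1/(2q)}\qquad\mbox{for all }h\ge1,\ 0\le t\le2\theta .
\]
Let $M_i$ be the supremum of $1+u$ on $[\frac12(1+2^{-i})\theta,2\theta]\times B_{2-2^{-i}}$. By Theorem \ref{thm.upper} the sequence $M_i$ is bounded. The same theorem, applied to two consecutive cylinders, gives
\[
M_i\le C\big(4^iM_{i+1}^{1/(2q)}\big)^q=C\,4^{qi}M_{i+1}^{1/2}.
\]
Iterating this inequality we obtain $M_0\le C$.\qed

\noindent\textbf{Remarks.} (i) To recover the familiar pointwise form, take a Lebesgue point $(t_0,x_0)$ with $u(t_0,x_0)>0$ and put $k=u(t_0,x_0)/H$. If $u$ is a solution in $[t_0-2\theta,t_0+2\theta]\times B_{4r}(x_0)$, then
\[
u(t_0,x_0)\le H^2\inf_{B_r(x_0)}u(t)\qquad\mbox{for }t_0+\theta\le t\le t_0+2\theta .
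\]
For $F(u)=u^m$ the time $\theta$ is proportional to $r^{2s}u(t_0,x_0)^{1-m}$, as in \cite{D88,DGV}.

\noindent(ii) The same $H$ and $\delta_0$ work for all $u^m$ with $m\ge1$, for ${\rm e}^u-1$, for $u\,{\rm e}^{-1/u}$, and for all the approximations $(u-1)_++\kappa u$, $\kappa>0$, of the Stefan nonlinearity.

\begin{prop}[Optimality of the range]\label{prop.sharp}
Let $N>2s$, $0<m\le(N-2s)/N$, $F(u)=u^m$ and $\A_t=(-\Delta)^s$. Then \eqref{H} fails for every choice of $H$ and $\delta_0$, even for bounded solutions.
\end{prop}

\Proof Let $k=r=1$. By \cite{DPQRV}, every datum $0\le u_0\in L^1\cap L^\infty(\RR^N)$ generates a bounded nonnegative energy solution $u\in C([0,\infty);L^1(\RR^N))$. Take $u_0\not\equiv0$. After rescaling time and amplitude we may assume $u(\theta)\not\equiv0$. Let $a=2s/(1-m)\le N$. The functions $u_\lambda(t,x)=\lambda^au(t,\lambda x)$ are solutions, and as $\lambda\to\infty$,
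\[
\sup_{B_1}u_\lambda(\theta)\to\infty,\qquad\inf_{B_1}u_\lambda(3\theta)\le C\lambda^{a-N}\int_{|x|>\lambda/2}u(3\theta)\rd x\to0 .
\]
This contradicts \eqref{H}.\qed

The freedom in the kernel lets us include the operator studied in \cite{BV}. In a bounded $C^2$ domain $\Omega$, with $\delta(x)=\dist(x,\partial\Omega)$, the spectral fractional Laplacian is
\[
(-\Delta_\Omega)^sf(x)={\rm P.V.}\int_\Omega\big(f(x)-f(y)\big)J(x,y)\rd y+W(x)f(x),
\]
where, by \cite{SV} and \cite[Section 2]{BFV},
\begin{equation}\label{SFL}
J(x,y)\asymp\frac1{|x-y|^{N+2s}}\Big(1\wedge\frac{\delta(x)}{|x-y|}\Big)\Big(1\wedge\frac{\delta(y)}{|x-y|}\Big),\qquad W\asymp\delta^{-2s}.
\end{equation}
Local solutions are defined as in Definition \ref{def.sol}, with the bilinear form of this operator and with $v\delta\in L^1(I\times\Omega)$ in place of the condition on $\T$.

\begin{cor}\label{cor.SFL}
Theorem \ref{thm.H} holds for nonnegative local solutions of $\partial_tu+(-\Delta_\Omega)^sF(u)=0$, around any $x_0$ with $B_{8r}(x_0)\subset\Omega$. The constants depend only on $N,s,\mu$ and $\Omega$.
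\end{cor}

\Proof The bounds \eqref{SFL} are scale invariant, so let $r=1$ and $x_0=0$. For $x\in B_4$ put
\[
f(t,x)=\int_{\Omega\setminus B_5}v(t,y)J(x,y)\rd y,\qquad a(x)=W(x)+\int_{\Omega\setminus B_5}J(x,y)\rd y .
\]
By \eqref{SFL}, $a\asymp1$ and $f(t,x)\asymp f(t,0)$. We redefine $v=Lf(t,0)$ on $B_6\setminus B_5$ and $v=0$ outside $B_6$, with $L$ a large constant.

Let $K=J$ on $B_5\times B_5$. For $x\in B_4$ let $K=a_1(t,x)|x-y|^{-N-2s}$ if $y\in B_6\setminus B_5$, and $K=a_2(t,x)|x-y|^{-N-2s}$ if $y\notin B_6$. We choose $a_1\asymp1/L$ so that $\int_{B_5^c}vK\rd y=f$. If $L$ is large, we can then choose $a_2\asymp1$ so that $\int_{B_5^c}K\rd y=a$. Extend $K$ by symmetry, and by $|x-y|^{-N-2s}$ on the remaining pairs. The equation in $B_4$ is unchanged, and Theorem \ref{thm.H} applies.\qed

\section{Bounds and boundary behaviour for the Dirichlet problem}\label{sect.Dir}

In this section $\mu=1$, so that $D(\sigma)=F(\sigma)/\sigma$ is nondecreasing. Let $\Omega$ be any bounded open set, and let $\mathcal H$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\RR^N)$.

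\begin{defn}
A function $u\ge0$, vanishing outside $\Omega$, solves the {\sl Dirichlet problem} with datum $u_0$ if:
\begin{itemize}
\item $u\in C((0,\infty);L^1(\Omega))$, $v\in L^2_{\rm loc}((0,\infty);\mathcal H)$, and $u(t)\to u_0$ in $L^1_{\rm loc}(\Omega)$ as $t\to0$;
\item \eqref{weak} holds with equality for all $0<t_1<t_2$ and all bounded $\xi\in\mathcal H$.
\end{itemize}
\end{defn}

Fix $r>0$, and let $\Omega_r$ be the union of the balls $B_r(x)$ with $B_{4r}(x)\subset\Omega$. Let $M_0$ be the supremum of the mean values of $u_0$ on these balls. We assume $M_0>0$ and set
\[
t_*=\frac{r^{2s}}{D(c_0M_0)},\qquad c_0=2^{-N-4},\qquad M(t)=\|u(t)\|_{L^\infty(\Omega)} .
\]

\begin{thm}\label{thm.ell}
For every solution of the Dirichlet problem, $M(t)$ is finite and nonincreasing for $t>0$, and
\begin{equation}\label{abs}
\int_{M(t)}^\infty\frac{{\rm d}\sigma}{F(\sigma)}\ge c\,|\Omega|^{-\nu}\,t .
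\end{equation}
Moreover, there is a constant $C=C(N,s,\Lambda,\diam(\Omega)/r)$ such that
\begin{equation}\label{ell}
M(t)\le C\inf_{\Omega_r}u(t)\qquad\mbox{for all }t\ge t_* .
\end{equation}
\end{thm}

\Proof We scale to $r=1$. Except in \eqref{abs}, constants may depend on $\diam(\Omega)$.

\Step{1}{Upper bounds.} If $g(0)=0$, the proof of Lemma \ref{lem.ent} works for every Lipschitz $\psi\ge0$ with compact support in $\RR^N$. Take $g=\chi_{\{\sigma>0\}}$. By \eqref{Eg}, $\E_t(v,g(u)\psi)\ge\E_t(v,\psi)$. So $u$ is a subsolution in every ball of $\RR^N$, and it is bounded for positive times by Corollary \ref{cor.upper}.

Next take $g=\chi_{\{\sigma>k\}}$ and $\psi=1$ on $\Omega$, and keep only the points $y\notin\Omega$ in \eqref{Eg}:
\[
\partial_t\int(u-k)_+\le-c|\Omega|^{-\nu}F(k)\,|\{u>k\}| .
\]
By Lemma \ref{lem.mov}, $M(t)\le k(t)$ for $t\ge t_1>0$, where $k'=-c|\Omega|^{-\nu}F(k)$ and $k(t_1)=M(t_1)$. This gives the monotonicity and \eqref{abs}.

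\Step{2}{The elliptic inequality.} For every centre in $\Omega$, the function $\T$ is comparable to $\int_\Omega v$. Write $\mathcal I(t_1,t_2)=\int_{t_1}^{t_2}\int_\Omega v$. For $2\tau<t$, Corollary \ref{cor.upper} and Theorem \ref{thm.lower} give
\begin{align}
\tau D(k)\ge\delta\quad&\Longrightarrow\quad M(t-\tau)\le C_\delta\big(k+\mathcal I(t-2\tau,t-\tau)\big),\label{U}\\
\tau D(k)\le\delta_0,\ \ \mathcal I(t-2\tau,t-\tau)\ge C_1k\quad&\Longrightarrow\quad\inf_{\Omega_r}u(t)\ge k/2 .\label{Lo}
\end{align}
We claim that
\begin{equation}\label{star}
t\ge t_*,\quad tD(k)\le2\delta_0\quad\Longrightarrow\quad\inf_{\Omega_r}u(t)\ge ck .
\end{equation}
Indeed, the hypotheses force $k<c_0M_0$. Take $\tau<t/2$ so close to $t/2$ that $u(t-2\tau)$ has mean value at least $M_0/2$ on one of the balls. Then \eqref{mass} gives $\mathcal I(t-2\tau,t-\tau)\ge cM_0$, and \eqref{Lo} applies at the level $ck$.

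Now let $t\ge t_*$ and $k=M(t)/(C_{\delta_0}(1+C_1))$, which we may assume positive. If $tD(k)\le2\delta_0$, then \eqref{ell} follows from \eqref{star}. Otherwise take $\tau=\delta_0/D(k)<t/2$. Since $M(t)\le M(t-\tau)$, \eqref{U} gives $\mathcal I(t-2\tau,t-\tau)\ge C_1k$, and \eqref{ell} follows from \eqref{Lo}.\qed

\begin{thm}[Global Harnack principle]\label{thm.GHP}
Assume in addition that $K$ does not depend on $t$, and that $F(\sigma)/\sigma^m$ is nonincreasing for some $m\ge1$. Let $\Phi_1>0$ be the first eigenfunction of $\A$ in $\mathcal H$, with $\|\Phi_1\|_\infty=1$. Then
\[
F(u(t,x))\asymp F(M(t))\,\Phi_1(x)\qquad\mbox{for all }t\ge2t_*\mbox{ and a.e. }x\in\Omega ,
\]
with constants depending only on $N,s,\Lambda,m$ and $\diam(\Omega)/r$.
\end{thm}

\Proof Let $r=1$, and let $\phi\in\mathcal H$ solve $\A\phi=1$ in $\Omega$. By the maximum principle, $0<\phi\le C$ a.e. in $\Omega$. It suffices to prove the estimate with $\phi$ in place of $\Phi_1$. Indeed, applying it to $F(u)=u$ and $u={\rm e}^{-\lambda_1t}\Phi_1$ then gives $\Phi_1\asymp\phi$. Fix $t\ge2t_*$ and write $M=M(t)$, which we may assume positive.

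\Step{1}{The solution is not much larger at earlier times.} The conclusion of \eqref{star} fails for $k=2M/c$, so $tD(2M/c)>2\delta_0$. Since $D(\lambda\sigma)\le\lambda^{m-1}D(\sigma)$ for $\lambda\ge1$, we can choose a small constant $\delta$ such that $\tau=\delta/D(M)$ satisfies $2\tau<t$ and $\tau D(4M)\le\delta_0$. Then \eqref{Lo} with $k=4M$ gives $\mathcal I(t-2\tau,t-\tau)\le CM$, and \eqref{U} gives $M(t_1)\le C_2M$, where $t_1=t-\tau\ge t_*$.

\Step{2}{Upper bound.} For $\lambda>0$ we repeat the proof of Lemma \ref{lem.ent} with the test function $\xi=1\wedge n(v-\lambda\phi)_+$. Since $\E(v-\lambda\phi,\xi)\ge0$ and $\E(\lambda\phi,\xi)=\lambda\int\xi$, in the limit $n\to\infty$ we get
\[
\partial_tY\le-\lambda|E|,\qquad\mbox{where }Y=\int\big(u-\beta(\lambda\phi)\big)_+,\quad E=\{v>\lambda\phi\}.
\]
The function $\beta(\sigma)/\sigma$ is nonincreasing, so $|\lambda\partial_\lambda Y|\le\int_E\beta(\lambda\phi)\le C_2M|E|$ after time $t_1$. We apply Lemma \ref{lem.mov} in the variable $\log\lambda$. It shows that $Y$ is nonincreasing along $\lambda(t')=C_2M/(t'-t_1)$. Since $Y\to0$ as $t'\downarrow t_1$, we conclude that $v(t)\le C_2M\phi/\tau=CF(M)\phi$.

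\Step{3}{Lower bound.} By \eqref{ell}, $v\ge\ell:=cF(M)$ on a fixed unit ball during $[t_1,t]$. Let $\lambda\le\kappa F(M)$, with $\kappa$ a small constant, so that $v-\lambda\phi\ge\ell/2$ on that ball. For $\xi=1\wedge n(\lambda\phi-v)_+$ we then have $\E(v-\lambda\phi,\xi)\le-c\ell\int\xi$. Hence
\[
\partial_tY\le(\lambda-c\ell)|E|\le-cF(M)|E|,\quad\mbox{where }Y=\int\big(\beta(\lambda\phi)-u\big)_+,\ \ E=\{v<\lambda\phi\}.
\]
Also $\lambda\partial_\lambda Y\le\beta(C\lambda)|E|\le CM(\lambda/F(M))^{1/m}|E|$. Along $\lambda(t')=\kappa F(M)((t'-t_1)/\tau)^m$ this gives $\lambda'\partial_\lambda Y\le C\kappa^{1/m}F(M)|E|$. So $Y$ is nonincreasing along this curve if $\kappa$ is small. It tends to $0$ as $t'\downarrow t_1$, and therefore $v(t)\ge\kappa F(M)\phi$.\qed

\noindent\textbf{Remarks.} (i) Estimate \eqref{abs} is independent of the initial datum. It is an absolute upper bound whenever $\int^\infty{\rm d}\sigma/F(\sigma)<\infty$.

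\noindent(ii) For $F(u)=u^m$, $m>1$, estimates \eqref{abs} and \eqref{star} give $M(t)\asymp t^{-1/(m-1)}$ for $t\ge t_*$. Theorem \ref{thm.GHP} then reads $u\asymp\Phi_1^{1/m}t^{-1/(m-1)}$. This is the form of the estimates in \cite{BV,BFR,BFV}, obtained here with no regularity of the kernel or of the domain. For $F(u)=u$ it is a form of the intrinsic ultracontractivity proved by Kulczycki \cite{Ku} for stable processes.

\section{Comments, extensions and open problems}

\noindent$\bullet$ {\sc The limit $s\to1$.} The proofs use the pointwise lower bound on $K$ in an essential way, and we do not claim uniform constants for kernels normalized by the factor $1-s$. It would be interesting to know whether the local equation with measurable coefficients has a Harnack constant independent of $F$.

\medskip
\noindent$\bullet$ {\sc The boundary.} Theorem \ref{thm.GHP} does not extend to the spectral operator in general, because of the anomalous boundary behaviour found in \cite{BFV}. We do not know what replaces it for time-dependent kernels, or for nonlinearities that vanish to infinite order.

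\medskip
\noindent$\bullet$ {\sc General nonlinearities.} Proposition \ref{prop.L1} needs no structure on $F$ beyond continuity and monotonicity. It may therefore be useful also for nonlinearities outside the class \eqref{F}.

\begin{thebibliography}{99}\small

\bibitem{AL} H. W. Alt, S. Luckhaus, \emph{Quasilinear elliptic-parabolic differential equations}, Math. Z. 183 (1983).

\bibitem{AC} D. G. Aronson, L. A. Caffarelli, \emph{The initial trace of a solution of the porous medium equation}, Trans. Amer. Math. Soc. 280 (1983).

\bibitem{BFR} M. Bonforte, A. Figalli, X. Ros-Oton, \emph{Infinite speed of propagation and regularity of solutions to the fractional porous medium equation in general domains}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{BFV} M. Bonforte, A. Figalli, J. L. V\'azquez, \emph{Sharp global estimates for local and nonlocal porous medium-type equations in bounded domains}, Anal. PDE 11 (2018).

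\bibitem{BFM} M. Bonforte, C. Fuertes-Mor\'an, \emph{Sharp boundary estimates and Harnack inequalities for fractional porous medium type equations}, arXiv:2502.21023.

\bibitem{BV14} M. Bonforte, J. L. V\'azquez, \emph{Quantitative local and global a priori estimates for fractional nonlinear diffusion equations}, Adv. Math. 250 (2014).

\bibitem{BV} M. Bonforte, J. L. V\'azquez, \emph{A priori estimates for fractional nonlinear degenerate diffusion equations on bounded domains}, Arch. Ration. Mech. Anal. 218 (2015).

\bibitem{CCV} L. Caffarelli, C. H. Chan, A. Vasseur, \emph{Regularity theory for parabolic nonlinear integral operators}, J. Amer. Math. Soc. 24 (2011).

\bibitem{CDS} F. M. Cassanello, F. De Filippis, C. Stanko, \emph{Integral Harnack inequality and expansion of positivity for fractional porous medium equation}, arXiv:2609.18809.

\bibitem{DK} B. E. J. Dahlberg, C. E. Kenig, \emph{Non-negative solutions of generalized porous medium equations}, Rev. Mat. Iberoamericana 2 (1986).

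\bibitem{DF} F. De Filippis, \emph{Local boundedness for weak solutions to fractional porous medium equation}, arXiv:2602.23001.

\bibitem{DPQRV} A. de Pablo, F. Quir\'os, A. Rodr\'iguez, J. L. V\'azquez, \emph{A general fractional porous medium equation}, Comm. Pure Appl. Math. 65 (2012).

\bibitem{D88} E. DiBenedetto, \emph{Intrinsic Harnack type inequalities for solutions of certain degenerate parabolic equations}, Arch. Rational Mech. Anal. 100 (1988).

\bibitem{DGV} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack estimates for quasi-linear degenerate parabolic differential equations}, Acta Math. 200 (2008).

\bibitem{DGVbook} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

\bibitem{HP} M. A. Herrero, M. Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985).

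\bibitem{HJX} M. Huo, T. Jin, J. Xiong, \emph{Boundary regularity for fractional porous medium-type equations in bounded domains}, arXiv:2610.16113.

\bibitem{KW} M. Kassmann, M. Weidner, \emph{The parabolic Harnack inequality for nonlocal equations}, Duke Math. J. 173 (2024).

\bibitem{Ku} T. Kulczycki, \emph{Intrinsic ultracontractivity for symmetric stable processes}, Bull. Polish Acad. Sci. Math. 46 (1998).

\bibitem{SV} R. Song, Z. Vondra\v{c}ek, \emph{Potential theory of subordinate killed Brownian motion in a domain}, Probab. Theory Related Fields 125 (2003).

\bibitem{Ta} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976).

\end{thebibliography}
\end{document}
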